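# The algebraic difference of a Cantor set and a null set: The Erdős similarity problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an arbitrary Cantor set $C_1$ on the line and ask whether there is a Cantor set $C_2$ of Lebesgue measure zero such that $C_2-tC_1$ contains an interval for every $t\ne0$. We prove that there always is. The proof establishes the Erdős similarity conjecture for all uncountable sets, and reduces the conjecture to sets whose closure is countable and of finite Cantor–Bendixson rank. The main tool is a random set governed by a barely supercritical branching process. We also prove the version of the conjecture "in the large" for every unbounded set.

*Keywords:* differences of Cantor sets, Erdős similarity conjecture, random fractals, branching processes.

## 1. Introduction

Whether the algebraic difference
$$C_2-C_1=\{y-x: x\in C_1,\ y\in C_2\}$$
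of two Cantor sets contains an interval is a question that goes back to the work of Palis and Takens [20] on homoclinic bifurcations. They conjectured that this is typical once the dimensions add up to more than one. Moreira and Yoccoz [19] proved it for generic nonlinear Cantor sets. Dekking, Simon and Székely [5] proved it for Larsson's random Cantor sets, using a supercritical branching process (see also [6]).

In those results both sets are typical and have positive dimension. Here we let $C_1$ be an *arbitrary* Cantor set, however thin, and look for a partner $C_2$ of measure zero. For a single difference, a partner exists by a theorem of Erdős, Kunen and Mauldin [9]. We want one partner that gives an interval in $C_2-tC_1$ for all $t\neq0$ at once.

This requirement leads to a well-known problem. A *copy* of $A\subset\mathbb R$ is a set $x+tA$ with $t\ne0$. The set $A$ is *universal* if every measurable set of positive measure contains a copy of it. Finite sets are universal, by the Lebesgue density theorem. Erdős [8] conjectured in 1974 that no infinite set is. The link with differences is that, for any set $G$,
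$$x\in G-tA\quad\Longleftrightarrow\quad (x+tA)\cap G\ne\varnothing. \tag{1}$$
Thus $G-tA=\mathbb R$ for all $t\ne0$ precisely when the complement of $G$ contains no copy of $A$.

The conjecture was proved for slowly decreasing sequences by Falconer [10] and Eigen [7], and for sums of three infinite sets by Bourgain [3]. OpenAI recently proved it for geometric sequences; see the exposition [14]. Kolountzakis [16] proved it for every infinite set when a null set of scales $t$ is disregarded.

The case of Cantor sets has been studied as a problem in its own right; see the survey [15]. Gallagher, Lai and Weber [11] settled it for sets of positive Newhouse thickness. Kolountzakis [17] treated certain thinner sets, and Shmerkin and Yavicoli [21] treated sets satisfying a lower bound on a logarithmic dimension. Iosevich and Yavicoli [13] gave families of logarithmic dimension zero to which Bourgain's theorem applies. To our knowledge, all earlier results need an assumption on the size or the arithmetic structure of the Cantor set. We need none.

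### 1.1. Trees and the main results

We write $|E|$ for the Lebesgue measure of $E$. A Cantor set is a nonempty, compact, nowhere dense subset of $\mathbb R$ without isolated points.

Let $0<\eta\le1$. An *$\eta$-tree of depth $0$* is a single point. An *$\eta$-tree of depth $n+1$* is a union $F=F_1\cup F_2$ of two $\eta$-trees of depth $n$ such that
$$d:=\min F_2-\max F_1>0\qquad\text{and}\qquad \operatorname{diam}F_1,\ \operatorname{diam}F_2\le\eta d. \tag{2}$$
The *splitting number* $s(A)$ is the supremum of the depths of the $1$-trees contained in $A$. All copies of $A$ have the same splitting number, and every Cantor set has $s(A)=\infty$ (Lemma 2). The notion is adapted from Bateman's work [1] on directional maximal operators.

**Theorem 1.** *Let $A\subset\mathbb R$ be bounded with $s(A)=\infty$. For every $\varepsilon>0$ there is an open set $G$ with $|G|\le\varepsilon$ such that*
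$$G-tA=\mathbb R\qquad\text{for every }t\ne0 .$$
*In particular, the compact set $[0,1]\setminus G$ has measure at least $1-\varepsilon$ and contains no copy of $A$.*

**Corollary 1.** *No uncountable set is universal. More precisely, a universal set is bounded, its closure is countable, and only finitely many of its derived sets are nonempty.*

For Cantor sets, small measure can be improved to measure zero.

**Theorem 2.** *Let $C_1$ be any Cantor set.*

*(a) There is a Cantor set $C_2$ with $|C_2|=0$ such that $C_2-tC_1$ contains an interval for every $t\ne0$.*

*(b) There is an $F_\sigma$ set $M$ with $|M|=0$ such that $M-tC_1=\mathbb R$ for every $t\ne0$.*

**Corollary 2.** *A Borel set has a copy in every set of full measure if and only if it is countable.*

An unbounded set has no copy in $[0,1]$. For such sets the appropriate question, known as the Erdős problem *in the large*, asks for an avoiding set that nearly fills every unit interval. This was achieved for arithmetic progressions in [4], for sequences of subexponential growth in [18], and for further sequences in [12]. We answer it in general.

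**Theorem 3.** *Let $A\subset\mathbb R$ be unbounded and let $\varepsilon>0$. There is a closed set $E$ which contains no copy of $A$ and satisfies $|E\cap I|\ge1-\varepsilon$ for every interval $I$ of length one.*

We do not settle the original conjecture for sets of finite splitting number. The sequence $2^{-2^n}$, for example, is not covered.

Theorem 1 comes from two sets. The first, supplied by Kolountzakis's theorem, deals with all scales $t\in[1,2]$ outside a compact set of small measure. The second deals with *all* scales in an interval of length $\eta$, and it has density $O(\eta)$. Since this bound is linear in $\eta$, the exceptional scales can be removed interval by interval at a small total cost. The linear bound is the survival probability of a branching process with mean offspring $1+O(\eta)$. Critical percolation on trees was used to produce small sets in the Kakeya constructions of Bateman and Katz [1, 2], and the present construction is in that spirit.

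Section 2 proves the form of Kolountzakis's theorem that we need. In Section 3 we construct the random set and its branching process, and state the Main Lemma. Sections 4 and 5 deduce Theorems 1 and 2 from it. Section 6 proves Theorem 3, and Section 7 proves the Main Lemma.

## 2. Almost all scales

Let $\|y\|$ denote the distance from $y$ to the nearest integer. The following lemma is a quantitative form of the result of [16].

**Lemma 1.** *Let $0<\delta<1$ and $m\ge8\delta^{-4}$. Let $c_1,\dots,c_m$ be distinct real numbers, and put $\gamma=\min_{n\ne n'}|c_n-c_{n'}|$. For $q\ge m/\gamma$, define*
$$S_q=\bigl\{u\in\mathbb R:\ \text{there is }\theta\in\mathbb R\text{ with }\|\theta+quc_n\|\ge\delta/2\text{ for all }n\le m\bigr\}.$$
*Then $S_q$ is closed, and $|S_q\cap I|\le\delta$ for every interval $I$ of length one.*

*Proof.* The set $S_q$ is closed because $\theta$ may be restricted to $[0,1]$. Consider the $1$-periodic tent function
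$$\varphi(y)=\frac2\delta\Bigl(1-\frac{2\|y\|}{\delta}\Bigr)_+ .$$
It is a multiple of the autocorrelation of the indicator of an arc. Its Fourier coefficients are therefore nonnegative, with $\hat\varphi(0)=1$ and $\sum_k\hat\varphi(k)=\varphi(0)=2/\delta$. Put
$$Y_k(u)=\frac1m\sum_{n=1}^m e^{2\pi ikquc_n}.$$
If $u\in S_q$, then for a suitable $\theta$,
$$0=\frac1m\sum_{n=1}^m\varphi(\theta+quc_n)\ge1-\sum_{k\ne0}\hat\varphi(k)\,|Y_k(u)|. \tag{3}$$
For $\omega\ne0$ we have $\bigl|\int_Ie^{2\pi i\omega u}\,du\bigr|\le1/(\pi|\omega|)$. Expanding the square gives, for $k\neq0$,
$$\int_I|Y_k(u)|^2\,du\le\frac1m+\frac1{\pi q\gamma}\le\frac2m .$$
By (3) and the Cauchy–Schwarz inequality,
$$|S_q\cap I|\le\sum_{k\ne0}\hat\varphi(k)\int_I|Y_k(u)|\,du\le\frac2\delta\sqrt{\frac2m}\le\delta.\qquad\square$$

## 3. Notation and the Main Lemma

### 3.1. The geometry of the trees

Let $A^{(0)}$ be the closure of $A$, and let $A^{(n+1)}$ be the set of accumulation points of $A^{(n)}$. These are the *derived sets* of $A$.

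**Lemma 2.** *(a) If $A^{(n)}\ne\varnothing$, then $s(A)\ge n$. In particular, every Cantor set has infinite splitting number.*

*(b) If $s(A)=\infty$, then $A$ contains an $\eta$-tree of depth $n$ for every $\eta\in(0,1]$ and every $n$.*

*Proof.* (a) We show by induction that if an open set $V$ meets $A^{(n)}$, then $A\cap V$ contains a $1$-tree of depth $n$. This is clear for $n=0$.

If $V$ meets $A^{(n+1)}$, it contains two points $u<v$ of $A^{(n)}$. Take open intervals in $V$ centered at $u$ and $v$, of radius at most $(v-u)/4$. Each contains a $1$-tree of depth $n$ in $A$. The union of these two trees satisfies (2) with $\eta=1$.

(b) In a $1$-tree $F=F_1\cup F_2$ we have
$$\operatorname{diam}F=\operatorname{diam}F_1+d+\operatorname{diam}F_2\ge2\operatorname{diam}F_i\qquad(i=1,2).$$
So diameters are at least halved at each level. Choose an integer $L\ge1$ with $2^{1-L}\le\eta$. We claim that every $1$-tree of depth $Ln$ contains an $\eta$-tree of depth $n$. The case $n=0$ is trivial.

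Let $F=F_1\cup F_2$ have depth $L(n+1)$ and gap $d$. Descend $L-1$ further levels inside each of $F_1$ and $F_2$. This gives two $1$-trees of depth $Ln$, each of diameter at most $2^{1-L}d\le\eta d$, at distance at least $d$ from each other. By induction, each contains an $\eta$-tree of depth $n$. Their union is an $\eta$-tree of depth $n+1$. $\square$

We label the parts of an $\eta$-tree $F$ of depth $n$ by words $\mathbf i=i_1\dots i_k$ in the letters $1,2$, with $k\le n$. The empty word is $\Lambda$, and $F_\Lambda=F$. For $k<n$, the decomposition in (2) is written
$$F_{\mathbf i}=F_{\mathbf i1}\cup F_{\mathbf i2},\qquad d_{\mathbf i}=\min F_{\mathbf i2}-\max F_{\mathbf i1}.$$
For words of length $n$, the set $F_{\mathbf i}$ is a single point.

### 3.2. The probability space

Fix $0<\eta<1/8$, a scale $t_0>0$, and an $\eta$-tree $F$ of depth $n\ge1$. To each word $\mathbf i$ of length less than $n$, attach a random variable $U_{\mathbf i}$. These variables are independent and uniform on $[0,1]$. Define the periodic open sets
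$$H_{\mathbf i}=\Bigl\{y\in\mathbb R:\ \Bigl\|\frac{y}{2t_0d_{\mathbf i}}+U_{\mathbf i}\Bigr\|<\frac14+2\eta\Bigr\}. \tag{4}$$
Each $H_{\mathbf i}$ fills slightly more than half of the line. Translation by $t_0d_{\mathbf i}$ nearly interchanges it with its complement.

Our random open set is
$$G(F,t_0)=\bigcup_{i_1\dots i_n}\ H_\Lambda\cap H_{i_1}\cap H_{i_1i_2}\cap\dots\cap H_{i_1\dots i_{n-1}}. \tag{5}$$
The condition $y\in G(F,t_0)$ is open jointly in $y$ and the $U_{\mathbf i}$, so Fubini's theorem applies to it.

### 3.3. The branching process

Fix $y\in\mathbb R$. Declare the root $\Lambda$ alive. If $\mathbf i$ is alive and $y\in H_{\mathbf i}$, then both $\mathbf i1$ and $\mathbf i2$ are alive. Otherwise neither is. Let $\mathcal Z_k(y)$ be the number of living words of length $k$.

The events $\{y\in H_{\mathbf i}\}$ are independent, and each has probability $\frac12+4\eta$. Hence $(\mathcal Z_k(y))_{k\le n}$ is a Galton–Watson process in which an individual has two children with probability $\frac12+4\eta$, and none otherwise. Its mean offspring is $1+8\eta$. By (5),
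$$y\in G(F,t_0)\quad\Longleftrightarrow\quad\mathcal Z_n(y)>0. \tag{6}$$

The next statement contains all that we use about this construction.

**Main Lemma.** *Let $0<\eta<1/8$ and $t_0>0$, and let $F$ be an $\eta$-tree of depth $n\ge1/(8\eta)$.*

*(a) Every realization satisfies $G(F,t_0)-tF=\mathbb R$ for all $t\in[t_0,(1+\eta)t_0]$.*

*(b) For every $y\in\mathbb R$, we have $\mathbb P\bigl(y\in G(F,t_0)\bigr)\le32\eta$.*

## 4. The proof of Theorem 1

### 4.1. The scales between 1 and 2

**Proposition 1.** *Let $s(A)=\infty$, let $I$ be a bounded interval, and let $\varepsilon>0$. There is an open set $G$ with $|G\cap I|\le\varepsilon$ such that $G-tA=\mathbb R$ for all $t\in[1,2]$.*

*Proof.* Choose $0<\delta<1/16$ with $65\delta|I|\le\varepsilon$. Since $A$ is infinite, we can apply Lemma 1 with distinct points $c_1,\dots,c_m\in A$ and some $q\ge m/\gamma$. The set $S=S_q\cap[1,2]$ is compact, and $|S|\le\delta$.

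Let $U$ be uniform on $[0,1]$, and put
$$G_0=\{y:\ \|qy+U\|<\delta/2\}.$$
Then $\mathbb P(y\in G_0)=\delta$ for every $y$. Suppose that $t\in[1,2]\setminus S$ and $x\in\mathbb R$. Taking $\theta=qx+U$ in the definition of $S_q$, we find an $n$ with $x+tc_n\in G_0$. So by (1), every realization satisfies
$$G_0-tA=\mathbb R\qquad\text{for all }t\in[1,2]\setminus S. \tag{7}$$

It remains to treat the scales in $S$. Cover $S$ by finitely many intervals $[t_j,t_j+\eta_j]$, $1\le j\le J$, with
$$t_j\ge1,\qquad\eta_j>0,\qquad\sum_{j=1}^J\eta_j\le2\delta.$$
Then $\eta_j<1/8$ and $[t_j,t_j+\eta_j]\subset[t_j,(1+\eta_j)t_j]$. By Lemma 2(b), the set $A$ contains an $\eta_j$-tree $F^{(j)}$ of depth at least $1/(8\eta_j)$. Define
$$G=G_0\cup\bigcup_{j=1}^JG(F^{(j)},t_j).$$

By (7) and part (a) of the Main Lemma, every realization satisfies $G-tA=\mathbb R$ for all $t\in[1,2]$. By part (b),
$$\mathbb P(y\in G)\le\delta+32\sum_{j=1}^J\eta_j\le65\delta\qquad\text{for every }y.$$
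Thus $\mathbb E|G\cap I|\le65\delta|I|\le\varepsilon$, and some realization has $|G\cap I|\le\varepsilon$. $\square$

The intervals covering $S$ may be very short and very numerous. The argument uses only their total length.

### 4.2. All scales

*Proof of Theorem 1.* Enumerate as $(r_j,l_j)$, $j\ge1$, all pairs in which $r_j=\pm2^k$ for some $k\in\mathbb Z$, and $l_j\in\mathbb Z$. Since $A$ is bounded, there is a bounded open interval $I_j$ containing all the sets
$$x+t\,r_jA,\qquad x\in[l_j,l_j+1],\quad t\in[1,2]. \tag{8}$$
Apply Proposition 1 to the set $r_jA$, the interval $I_j$, and the number $\varepsilon2^{-j}$. Intersecting the resulting set with $I_j$ gives an open set $G_j$, with $|G_j|\le\varepsilon2^{-j}$, that meets every set in (8).

Every copy of $A$ occurs in (8) for some $j$. Hence $G=\bigcup_jG_j$ meets every copy of $A$, and $|G|\le\varepsilon$. The theorem follows from (1). $\square$

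*Proof of Corollary 1.* A universal set has a copy in $[0,1]$, so it is bounded. By Theorem 1 it has finite splitting number. Lemma 2(a) then gives $A^{(n)}=\varnothing$ for some $n$. Each set $A^{(k)}\setminus A^{(k+1)}$ consists of isolated points of $A^{(k)}$ and is therefore countable. So the closure $A^{(0)}$ is countable. $\square$

## 5. The proof of Theorem 2

### 5.1. A compact null set for a compact family of copies

**Proposition 2.** *Let $C$ be a Cantor set, and let $\Omega\subset\mathbb R\times(\mathbb R\setminus\{0\})$ be compact. There is a compact set $K$ with $|K|=0$ which meets $x+tC$ for every $(x,t)\in\Omega$.*

*Proof.* Call an open set *good* if it meets $x+tC$ for every $(x,t)\in\Omega$. We first show that for every good set $V$ and every $\varepsilon>0$, there is a good set $V'$ whose closure is a compact subset of $V$ of measure at most $\varepsilon$.

Let $P_1,P_2,\dots$ be a basis of the topology of $C$ consisting of nonempty relatively clopen sets. Each $P_i$ is a Cantor set. By Theorem 1, there is an open set $G_i$ with $|G_i|\le\varepsilon2^{-i}$ that meets every copy of $P_i$. Put
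$$W=V\cap\bigcup_iG_i .$$
Then $|W|\le\varepsilon$, and $W$ is good. Indeed, let $(x,t)\in\Omega$. Since the open set $V$ meets $x+tC$, it contains $x+tP_i$ for some $i$, and this set meets $G_i$.

Write $W$ as an increasing union of open sets $W_k$ whose closures are compact subsets of $W$. The sets
$$\{(x,t):\ (x+tC)\cap W_k\ne\varnothing\}$$
are open, increase with $k$, and cover $\Omega$. By compactness one of them covers $\Omega$, and we take $V'$ to be the corresponding $W_k$.

Starting from $V_0=\mathbb R$, we obtain good sets $V_j$ such that $\overline{V_j}$ is a compact subset of $V_{j-1}$ and $|\overline{V_j}|\le1/j$. Let $K=\bigcap_{j\geq1}\overline{V_j}$. This is a compact null set. For $(x,t)\in\Omega$, the compact sets $(x+tC)\cap\overline{V_j}$ are nonempty and decreasing, so $K$ meets $x+tC$. $\square$

### 5.2. The construction of $M$ and $C_2$

*Proof of Theorem 2.* Put $T_j=\{t:\ 1/j\le|t|\le j\}$ for $j\geq1$.

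For (b), apply Proposition 2 to $C_1$ with $\Omega=[-j,j]\times T_j$, and let $M$ be the union over $j$ of the resulting compact null sets. It meets every copy of $C_1$, so (1) applies.

For (a), fix $c\in C_1$. Choose relatively clopen sets $P_j\subset C_1$ containing $c$, of diameter at most $2^{-j}/j$. Apply Proposition 2 to the Cantor set $P_j-c$ with $\Omega=[0,2^{-j}]\times T_j$, and call the result $K_j$. All the copies involved lie in $[-2^{1-j},2^{1-j}]$, so we may assume that $K_j$ does too. Then
$$K=\{0\}\cup\bigcup_jK_j$$
is a compact null set. By (1),
$$K-tC_1\supset[0,2^{-j}]-tc\qquad\text{for all }t\in T_j .$$
Thus $K-tC_1$ contains an interval for every $t\ne0$.

Finally, we enlarge $K$ to a Cantor set. Let $(z_i)$ be a dense sequence in $K$, let $D$ be the middle-third Cantor set, and put
$$C_2=K\cup\bigcup_{i\ge1}(z_i+2^{-i}D).$$
This set is compact, because the added pieces contain points of $K$ and their diameters tend to zero. It has no isolated points, and it has measure zero. It is therefore a Cantor set with the required property. $\square$

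*Proof of Corollary 2.* If $A$ is countable and $E$ has full measure, then $x+A\subset E$ for almost every $x$. An uncountable Borel set contains a Cantor set $C_1$. The complement of the set $M$ in Theorem 2(b) has full measure and contains no copy of $C_1$. $\square$

## 6. Unbounded sets

We now use Lemma 1 with the roles of translation and scale interchanged. Far-apart points of $A$ land in disjoint regions of the line, so each can be given its own periodic set.

*Proof of Theorem 3.* We may assume $\varepsilon<1$. Put $\delta=\varepsilon/2$ and fix an integer $m\ge8\delta^{-4}$. For $j\ge1$ and $a\in A$, define the compact set
$$W_j(a)=\{x+ta:\ |x|\le j,\ 1/j\le|t|\le j\}.$$
For fixed $j$, this set leaves every bounded region as $|a|\to\infty$. We can therefore choose points $a_{j,0},\dots,a_{j,m}\in A$, recursively in $j$, so that any two of the sets $W_j(a_{j,n})$, for $j\ge1$ and $0\le n\le m$, are at distance greater than $3$.

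Fix $j$, and write $a_n=a_{j,n}$ and $W_n=W_j(a_n)$. The numbers
$$c_n=\frac1{a_n-a_0},\qquad1\le n\le m,$$
are distinct and nonzero. Choose $q$ so large that Lemma 1 applies to them and $q|c_n|\ge1$ for every $n$. For $1\le n\le m$, put
$$G_n=\{y:\ \|qc_ny\|<\delta/2\}.$$
This set has density $\delta$ and period at most one, so it has measure at most $2\delta$ in every unit interval. Let $G_0$ be an open set that contains the compact set $S_q\cap W_0$ and exceeds it by measure at most $\delta$. By Lemma 1, $G_0$ also has measure at most $2\delta$ in every unit interval.

Let $|x|\le j$ and $1/j\le|t|\le j$, and put $y_n=x+ta_n\in W_n$. We claim that $y_n\in G_n$ for some $n$ with $0\le n\le m$. If $y_0\in S_q$, then $y_0\in G_0$. Otherwise, we use the identity
$$qc_ny_n=qt+qy_0c_n\qquad(1\le n\le m).$$
Taking $u=y_0$ and $\theta=qt$ in the definition of $S_q$, we find an $n\geq1$ with $y_n\in G_n$. This proves the claim.

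Intersect each $G_n$ with the open $1$-neighborhood of $W_n$. Let $G$ be the union of the resulting sets over all $n$ and $j$. It is open, and by the claim it meets every copy of $A$. A unit interval meets at most one of the neighborhoods, so it meets $G$ in measure at most $2\delta=\varepsilon$. The set $E=\mathbb R\setminus G$ has the required properties. $\square$

## 7. The proof of the Main Lemma

We keep the notation of Section 3. Part (a) is deterministic, and part (b) is an estimate for the branching process.

### 7.1. Every copy meets the random set

Fix a realization of the $U_{\mathbf i}$, a point $x\in\mathbb R$, and a scale $t\in[t_0,(1+\eta)t_0]$. We claim that for every word $\mathbf i$ of length less than $n$,
$$x+tF_{\mathbf i1}\subset H_{\mathbf i}\qquad\text{or}\qquad x+tF_{\mathbf i2}\subset H_{\mathbf i}. \tag{9}$$

Define the phase of a point $a$ by
$$\psi(a)=\frac{x+ta}{2t_0d_{\mathbf i}}+U_{\mathbf i},$$
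and put $\theta=\psi(\max F_{\mathbf i1})$.

By (2), a point $a\in F_{\mathbf i1}$ lies at most $\eta d_{\mathbf i}$ to the left of $\max F_{\mathbf i1}$. Therefore
$$|\psi(a)-\theta|\le\tfrac12(1+\eta)\eta<2\eta\qquad(a\in F_{\mathbf i1}).$$
A point $a\in F_{\mathbf i2}$ lies to the right of $\max F_{\mathbf i1}$, at a distance between $d_{\mathbf i}$ and $(1+\eta)d_{\mathbf i}$. Hence $\frac12\le\psi(a)-\theta\le\frac12(1+\eta)^2$, and so
$$\bigl|\psi(a)-(\theta+\tfrac12)\bigr|\le\eta+\tfrac12\eta^2<2\eta\qquad(a\in F_{\mathbf i2}).$$
Since $\|\theta\|+\|\theta+\frac12\|=\frac12$, one of these two norms is at most $\frac14$. On the corresponding half of $F_{\mathbf i}$, every phase has norm less than $\frac14+2\eta$. By (4), this proves (9).

Starting at the root and applying (9) repeatedly, we obtain a word $i_1\dots i_n$ such that
$$x+tF_{i_1\dots i_{k+1}}\subset H_{i_1\dots i_k}\qquad(0\le k<n).$$
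The single point of $F_{i_1\dots i_n}$ belongs to all the sets $F_{i_1\dots i_{k+1}}$. Its image therefore lies in
$$H_\Lambda\cap H_{i_1}\cap\dots\cap H_{i_1\dots i_{n-1}}\subset G(F,t_0).$$
Thus $x+tF$ meets $G(F,t_0)$. By (1), part (a) follows.

### 7.2. The survival probability

Let $p_k=\mathbb P(\mathcal Z_k(y)>0)$. Then $p_0=1$, and conditioning on the first generation gives
$$p_{k+1}=\bigl(\tfrac12+4\eta\bigr)\bigl(1-(1-p_k)^2\bigr)=(1+8\eta)\,p_k\Bigl(1-\frac{p_k}2\Bigr).$$
For $0<p\le1$ we have
$$\frac1{p(1-p/2)}=\frac1p+\frac1{2-p}\ge\frac1p+\frac12 .$$
Consequently,
$$\frac1{p_{k+1}}\ge\frac1{1+8\eta}\Bigl(\frac1{p_k}+\frac12\Bigr).$$
Iterating this inequality yields
$$\frac1{p_n}\ge\frac12\sum_{k=1}^n(1+8\eta)^{-k}=\frac{1-(1+8\eta)^{-n}}{16\eta}.$$
Since $n\ge1/(8\eta)$, we have $(1+8\eta)^n\ge1+8\eta n\ge2$. Hence $p_n\le32\eta$. By (6), this is part (b), and the Main Lemma is proved. $\square$
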